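\documentclass{article}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[text={6in,8.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ph}{\widehat{P}}
\newcommand{\Qh}{\widehat{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hf}{\tfrac12}

\title{Reducible surgeries and great webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a reducible surgery on a non-cable knot in $S^3$ has a lens space summand of order $2$, $3$ or $4$. The Cabling Conjecture therefore holds for every slope coprime to $6$. Combining this with Heegaard Floer homology, we show that a knot of any genus has at most one reducing slope, unless its reducing slopes are $\pm\{2,3\}$ or $\pm\{3,4\}$.
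\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $K$ is a nontrivial knot in $S^3$, and $S^3_n(K)$ is the manifold obtained by $n$-surgery on it. We call $n$ a \emph{reducing slope} if $S^3_n(K)$ contains a sphere which bounds no ball. Cable knots, among which we count torus knots, supply the only known examples: $lr$-surgery on the $(l,r)$-cable of $J$ is the connected sum of $S^3_{r/l}(J)$ and a lens space of order $l$.

\begin{conjecture}[Cabling Conjecture, Gonz\'alez-Acu\~na--Short \cite{GS}]
Every reducing slope of a knot in $S^3$ is the slope of a cabling annulus.
\end{conjecture}

The conjecture has been proved for torus knots \cite{Moser} and satellites \cite{Scharlemann}, so any counterexample is hyperbolic. It is also known for alternating knots \cite{MT}, strongly invertible knots \cite{EM}, genus one knots \cite{BZ}, knots of bridge number at most five \cite{HoffmanThesis, Grove} and thin knots \cite{DeYeso, BD}. In general, a reducing slope is a nonzero integer \cite{Gabai, GL87}, the surgered manifold has a lens space summand \cite{GL89}, and two reducing slopes of one knot are consecutive \cite{GL96}. In a counterexample, $|n|\le 2g(K)-1$ \cite{MS}, and $S^3_n(K)$ is not a connected sum of lens spaces \cite{Greene}.

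Hom, Lidman and Zufelt \cite{HLZ} used Heegaard Floer homology to narrow down the slope for a given knot. They showed that $2g(K)-1$ is the only candidate for a hyperbolic $L$-space knot, and that neither $L$-space knots nor knots of genus at most two have two reducing slopes. Further restrictions come from contact topology \cite{LS} and from $d$-invariants \cite{BD}. None of these results rules out a given slope with $|n|\ge2$ for all hyperbolic knots.

Our main theorem makes no assumption on the knot. Up to orientation, it leaves three possible lens spaces.

\begin{theorem}\label{thm:main}
If $S^3_n(K)$ is reducible, then either $K$ is a cable and $n$ is the cabling slope, or $S^3_n(K)$ has a summand homeomorphic to $\mathbb{R}P^3$, $L(3,1)$ or $L(4,1)$.
\end{theorem}

\begin{corollary}\label{cor:slopes}
A reducing slope of a non-cable knot satisfies $n\equiv 2 \pmod 4$, $n\equiv 4\pmod 8$ or $n\equiv\pm3\pmod 9$. In particular, the Cabling Conjecture holds for all slopes coprime to $6$.
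\end{corollary}

\begin{proof}
The group $H_1(S^3_n(K))$ is cyclic, so the order $l$ of a lens space summand is coprime to $n/l$.
\end{proof}

\begin{corollary}\label{cor:classes}
Let $K$ be a hyperbolic knot with reducing slope $n$. If $K$ is an $L$-space knot, then $g(K)\equiv 2$ or $8\pmod 9$. If $K$ is slice, then $|n|\le4$.
\end{corollary}

\begin{proof}
In the first case $n=2g(K)-1$ by \cite{HLZ}, and Corollary~\ref{cor:slopes} applies. In the second case, a lens space summand has order $|n|$ by \cite{BD}.
\end{proof}

Theorem~\ref{thm:main} also lets us remove both the genus hypothesis and the $L$-space hypothesis from the uniqueness results of \cite{HLZ}, apart from two pairs of slopes.

\begin{theorem}\label{thm:two}
If a knot in $S^3$ has two reducing slopes, then they are $\pm\{2,3\}$ or $\pm\{3,4\}$, and each of the two surgeries is the connected sum of a lens space and an integer homology sphere.
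\end{theorem}

The proof of Theorem~\ref{thm:main} starts from the great web of Gordon and Luecke \cite{GL89}, a disk meeting $K$ coherently whose boundary crosses a reducing sphere few times. We also rely on Hoffman's theorem on great cycles \cite{Hoffman}, and we refine the count by which Zufelt \cite{Zufelt} showed that the order $l$ of the lens space divides the number of vertices of the web. The web contains bands along which the dual knot doubles back on itself. Property~R shows that no band runs the full length of the knot. For $l\geq5$ we find a large family of parallel bands, and we fold the web along the longest one. The resulting surface has such large Euler characteristic that it yields a Scharlemann disk which cannot exist. The winding numbers used to locate this disk are a version of the counting arguments in \cite{DH, HM, MS}.

We do not settle the Cabling Conjecture for the three remaining lens spaces, nor exclude the two pairs in Theorem~\ref{thm:two}. The decisive inequality \eqref{eq:count} gives no information when $l\le4$.

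\section{Intersection graph preliminaries}\label{sec:prelim}

Let $X$ be the exterior of $K$, and write $M=S^3_n(K)=X\cup V$, where $V$ is the surgery solid torus. Suppose that $M$ is reducible. If $F\subset M$ is a surface meeting $V$ in meridian disks, its \emph{weight} $|F|$ is the number of these disks. Choose an essential sphere $\Ph$ of least weight $p$. Then $P=\Ph\cap X$ is incompressible and $\partial$-incompressible. Since $M$ is a rational homology sphere, $\Ph$ separates it and $p$ is even. We have $p=2$ exactly when $K$ is a cable and $n$ is the cabling slope.

In Sections~\ref{sec:prelim} and~\ref{sec:main} we assume $p\ge4$. Greene \cite{Greene} proved that only cabling surgeries give connected sums of lens spaces, so $M$ is not such a sum.

\subsection{Review of great webs}

Thin position \cite{Gabai} provides a sphere $\Qh\subset S^3$ transverse to $K$ such that, with $Q=\Qh\cap X$, no arc of $P\cap Q$ is $\partial$-parallel in either surface. These arcs are the edges of a graph $G_Q$ on $\Qh$, whose vertices are the disks of $\Qh\setminus \operatorname{int} Q$. As usual, we arrange that no circle of $P\cap Q$ lies in a disk face. Each vertex has a sign, that of the corresponding intersection of $\Qh$ with $K$.

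We label the components of $\partial P$, in order, by the \emph{half-integers} modulo $p$. Each label occurs once around each vertex of $G_Q$. By the parity rule, an edge between vertices of the same sign has labels differing by an odd integer. For $i\in\Z/p$, let $H_i$ be the $1$-handle of $V$ between the labels $i-\hf$ and $i+\hf$. The corners of faces which lie on $H_i$ are said to have label $i$.

An \emph{$x$-cycle} is a cycle of edges, on vertices of one sign, which can be oriented so that every edge has label $x$ at its tail. It is \emph{great} if it bounds a disk containing only vertices of that sign. A \emph{Scharlemann cycle} is the boundary of a disk face whose vertices have one sign and whose corners have one label. A \emph{great web} is a nonempty subgraph $\Lambda$, consisting of all vertices and edges contained in some disk of $\Qh$, such that its vertices have one sign and all but at most $p-2$ of the edge ends at them belong to $\Lambda$. The exceptional ends are called \emph{ghosts}.

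The following facts are collected in \cite[Section 2]{Zufelt}; see also \cite{Gordon, Grove}.

\begin{theorem}\label{thm:web}
Let $\Ph$ be any essential sphere of least weight $p\geq4$.
\begin{enumerate}[(1)]
\item \textup{(Gordon--Luecke \cite{GL89}, Parry \cite{Parry})} The graph $G_Q$ contains a great web and a Scharlemann cycle.
\item \textup{(Gordon--Luecke \cite{GL96})} All Scharlemann cycles of $G_Q$ have the same corner label and the same length $l\ge2$. The side of $\Ph$ containing their faces is a punctured lens space of order $l$.
\item \textup{(Hoffman \cite{HoffmanThesis, Hoffman})} Every great $x$-cycle in $G_Q$ is a Scharlemann cycle.
\end{enumerate}
\end{theorem}

We normalize the labels so that the corners of Scharlemann cycles lie on $H_0$. The side of $\Ph$ containing the even handles is \emph{black}, and the other side is \emph{white}. The \emph{depth} of a label $\theta$ is $|\theta|$, computed with the representative in $(-p/2,p/2)$. Labels other than $\pm\hf$ are \emph{regular}.

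Fix a great web $\Lambda$ with $v$ vertices, and put $\Delta=v-1$. If a component of $\Lambda$ has no ghost labelled $x$, then following the edges with label $x$ leads to a great $x$-cycle. Hence $\Lambda$ is connected, has exactly one ghost with each regular label and none labelled $\pm\hf$, and contains a Scharlemann cycle. The ghosts lie in the outer face of $\Lambda$. The other faces, which we call \emph{interior}, are disk faces of $G_Q$.

Write $(u,\theta)$ for the edge end at the vertex $u$ with label $\theta$. The edges of $\Lambda$ also form a bipartite graph $\Gamma$ on $\Ph$, whose vertices are the $p$ labels. Its regular vertices have valence $\Delta$, and the vertices $\pm\hf$ have valence $v$.

An edge of $\Lambda$ with labels $\theta$ and $-\theta$ is \emph{horizontal}, of depth $|\theta|$. Horizontal edges of depth $\hf$ are \emph{top edges}. A \emph{stack} of length $t$ is a maximal sequence of horizontal edges, of depths $\hf,\frac32,\dots,t-\hf$, in which consecutive edges cobound an interior bigon. These bigons have corners $\pm c$ for $c=1,\dots,t-1$. Each top edge begins exactly one stack, and $1\le t\le p/2$.

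\subsection{Properties of a minimal sphere}

Let $\sigma$ be a Scharlemann cycle with face $f$. Its edges and the vertices $\pm\hf$ cut $\Ph$ into $l$ disks, called the \emph{regions} of $\sigma$.

\begin{lemma}\label{lem:regions}
Every region $\beta$ has $|\beta|\le (p-2)/2$. The complement of a neighborhood of $H_0\cup f$ in the black side is a ball.
\end{lemma}

\begin{proof}
A neighborhood of $(\Ph\setminus\beta)\cup H_0\cup f$ is a punctured lens space. Its boundary is an essential sphere of weight $2p-2|\beta|-2$, which must be at least $p$. The complement in the second statement is bounded by a sphere of weight $p-2$, and the other side of that sphere is not a ball.
\end{proof}

\begin{lemma}\label{lem:handle}
Let $\cH$ be a $1$-handle attached to $\Ph$ in a side $Y$. Let $E\subset Y\cap X$ be a disk whose boundary lies on $\Ph\cup\partial\cH$ and runs algebraically $m\geq1$ times over $\cH$. Let $S$ be the sphere obtained by tubing $\Ph$ along $\cH$ and compressing along $E$, and suppose $|S|\le p$. If $m=1$, then $|S|=p$. If $m\ge2$, then $Y$ is black and the core of $\cH$ is nonzero in $H_1(Y,\Ph)$.
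\end{lemma}

\begin{proof}
If $m=1$, then $S$ is isotopic to $\Ph$. If $m\ge2$, then $\Ph$ and $S$ cobound a twice-punctured lens space, whose first homology is generated by the core of $\cH$. Suppose that $Y$ is white. Then one side of $S$ is a punctured sum of two lens spaces. The other side is either a ball or, by minimality and Theorem~\ref{thm:web} applied to $S$, a punctured lens space. In both cases $M$ is a sum of lens spaces, a contradiction.
\end{proof}

For $\cH=H_i$ we have $|S|=p-2$. If $B_c$ is a bigon with corners $\pm c$, we may also take $\cH$ to be the \emph{tube} $N(H_c\cup B_c\cup H_{-c})$, and then $|S|=p-4$.

Suppose that two stacks both have edges of depth $\theta$. These edges and the vertices $\pm\theta$ cut $\Ph$ into two disks. If both stacks reach depth $\theta+1$, the strips into which they cut $\partial H_{\theta+1/2}$ match the two disks at depth $\theta$ with the two at depth $\theta+1$.

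\begin{lemma}\label{lem:annulus}
Let $\gamma$ and $\gamma'$ be matching disks at depths $\theta$ and $\theta+1$, with $|\gamma|\le(p-2)/2$. Then $\gamma$ and $\gamma'$ have disjoint closures, and $|\gamma'|=|\gamma|$.
\end{lemma}

\begin{proof}
The two bigons and the handles $H_{\pm(\theta+1/2)}$ form a thickened annulus, which separates its side of $\Ph$ into two pieces. The ends of this annulus divide $\Ph$ into an annulus and two disjoint disks $O,O'$. One piece, $\Omega$, meets $\Ph$ in $O\cup O'$, so these disks match.

The sphere $\partial\Omega$ has weight $|O|+|O'|\le p-4$, and the complement of $\Omega$ contains a side of $\Ph$. Hence $\Omega$ is a ball. Pushing $O$ across $\Omega$ until it is parallel to $O'$ gives an essential sphere of weight $p-|O|+|O'|$. Thus $|O'|\ge|O|$, and by symmetry $|O|=|O'|\le(p-4)/2$. The other disk at depth $\theta$ has weight at least $p/2$, so $\gamma=O$ and $\gamma'=O'$.
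\end{proof}

\subsection{Stacks and Property R}

A stack of length $p/2$ would exhibit the core of $V$ as a band sum of two knots disjoint from $\Ph$. We rule this out; compare the case $v=l$ in \cite[Corollary 3.2]{Zufelt}.

\begin{proposition}\label{prop:R}
No stack has length $p/2$.
\end{proposition}

\begin{proof}
Suppose that the bigons of such a stack form the rectangle $B$. Write $N(K)=A\times[0,1]$, with $A$ an annulus, so that the components of $\partial P$ labelled $\pm\theta$ form a level set $\partial A\times\{s_\theta\}$. Then $B$ is vertical, and $N(K)\cup N(B)=T\times[0,1]$, where $T$ is obtained from $A$ by a band joining its two boundary components. Thus $T$ is a genus one Seifert surface for a knot $J\subset S^3$.

Let $E$ be the exterior of $T\times[0,1]$. The surface $P\cap E$ has boundary the curves $J\times\{s_\theta\}$. Let $W$ be the result of attaching a $2$-handle to $E$ along $J\times[0,1]$. The part of $V\cup N(B)$ between the extreme levels is such a handle, so $\Ph\subset W\subset M$. On the other hand, $W$ is $S^3_0(J)$ cut along the nonseparating torus obtained by capping off $T$.

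If $J$ is knotted, then $S^3_0(J)$ is irreducible \cite{Gabai}. So $\Ph$ bounds a ball in $S^3_0(J)$. This ball misses the torus, so it lies in $W\subset M$, which is impossible.

If $J$ is unknotted, then $T$ is compressible, and compressing it shows that $J\times\{s_\theta\}$ bounds a disk in $E\subset X$. This curve separates two boundary components of $P$ from the other $p-2$, contradicting incompressibility.
\end{proof}

\section{Lens space summands of order at least five}\label{sec:main}

To prove Theorem~\ref{thm:main}, we assume from now on that $l\ge5$ and derive a contradiction.

\subsection{Heights and winding numbers}

The first part of the next lemma is \cite[Proposition 3.1]{Zufelt}, and the second comes from the same count.

\begin{lemma}\label{lem:height}
Let $\sigma$ be a Scharlemann cycle in $\Lambda$. Then $v=lk$ for an integer $k$, and the vertices of $\Lambda$ can be numbered by $\Z/v$, in their order along $K$, so that the following hold.
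\begin{enumerate}[(1)]
\item The edges of $\sigma$ are $e_0,\dots,e_{l-1}$, where $e_j$ joins $(jk,\hf)$ to $(jk-d,-\hf)$ for a fixed $d$ with $\gcd(d,v)=k$. The region $\beta_j$ between $e_j$ and $e_{j+1}$ contains the ends $(u,\hf)$ and $(u-d,-\hf)$ for $jk<u<(j+1)k$.
\item The edges inside $\beta_j$ have \emph{heights} in $\Z/\Delta$ which increase by one from each edge to the next around every regular vertex. Those at each of $\pm\hf$ have heights $1,\dots,k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient the edges of $\Gamma$ from one class of its bipartition to the other, and let $\beta$ be a region. At a regular vertex all $\Delta$ edges point the same way. Hence there is a $\Z/\Delta$-valued function on the components of $\beta\setminus\Gamma$ which jumps by one across each oriented edge.

The direction of $K$ goes around the vertices of the two classes in opposite senses. So we may arrange that the function increases as we go around any vertex in this direction, and that it vanishes next to the first boundary edge of $\beta$. Define the height of an edge to be the value just after it.

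We can travel to the other boundary edge of $\beta$ along either of the vertices $\pm\hf$. So the numbers of edges in $\beta$ at these two vertices agree modulo $\Delta$. Both are at most $v-l<\Delta$, and hence they are equal.

The vertices of $\sigma$ cut $K$ into $l$ arcs, numbered cyclically. The region which meets the vertex $\hf$ along arc $j$ meets $-\hf$ along arc $j-q$, where $q$ is independent of $j$. Since $\sigma$ is a single cycle, $q$ is coprime to $l$. So all the arcs contain the same number $k-1$ of vertices of $\Lambda$, and we put $d=qk$.
\end{proof}

Let $\theta$ be regular and $1\le j\le l-1$. Allowing for the ghost, edges of $\Lambda$ at $(u,\theta)$ and $(u+jk,\theta)$ differ in height by $jk$ or $jk-1$. Neither number is congruent modulo $\Delta$ to an integer of absolute value at most $k-2$. Therefore:
\begin{equation}\label{eq:spacing}
\text{at most one of the edges at $(0,\theta),(k,\theta),\dots,((l-1)k,\theta)$ ends at a label $\pm\hf$.}
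\end{equation}

Orient the boundary of each face so that it passes through each corner $i$ from the label $i+\hf$ to the label $i-\hf$. Every edge then has two oppositely oriented \emph{sides}. We say that a side running from label $x$ to label $y$ \emph{covers} the labels $x+1,x+2,\dots,y-1$, read cyclically. Each label other than $x$ and $y$ is covered by exactly one side of the edge. For example, the white side of a top edge covers all regular labels, and the black side covers none.

Consecutive sides of an interior face cover consecutive intervals. So the face covers every label the same number of times, its \emph{winding number}. This number is zero only if all corners have the same label.

Call a top edge \emph{exposed} if its stack has length one.

\begin{lemma}\label{lem:faces}
\begin{enumerate}[(1)]
\item Each Scharlemann cycle in $\Lambda$ has exactly one exposed edge, and no other top edge is exposed.
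\item Ignore the sides of top edges. Then each regular label is covered at most once by each interior face, and is not covered by the outer face.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Lambda$ has $F$ interior faces, $T$ top edges and $s$ Scharlemann cycles. Fix a regular label $x$. There are $F+\Delta$ edges, of which $\Delta$ have an end labelled $x$. So exactly $F-T$ sides of non-top edges cover $x$.

The number of these sides on a given interior face does not depend on $x$. If it is zero, then the face either bounds a Scharlemann cycle, or has a top edge and only corners $\pm1$. Call faces of the second kind \emph{short}, and let $s'$ be their number. Then $F-T\ge F-s-s'$, that is,
\begin{equation}\label{eq:short}
s'\ge T-s,
\end{equation}
and equality implies (2).

We first find a short bigon. By \eqref{eq:short}, all but at most $2s$ top edges are the only top edge of some short face. Since $l\geq5$, some Scharlemann cycle has three edges with this property. Consider the short face at such an edge, say the edge from $(u,\hf)$ to $(u-d,-\hf)$. It has $m\geq1$ corners labelled $1$ followed by $m'\geq1$ corners labelled $-1$. If $m>1$, the edge at $(u,\frac32)$ ends at the label $\hf$. If $m'>1$, the edge at $(u-d,-\frac32)$ ends at $-\hf$. By \eqref{eq:spacing}, each of these happens for at most one of the three faces. So one of them is a bigon $B_1$.

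Now let $f$ be any other short face, with $m$ corners labelled $1$ and $m'$ labelled $-1$. Lemma~\ref{lem:handle}, applied to the tube around $B_1$, shows that $m=m'$. Let $X_w$ be the white side of $X$. The meridians of the white handles span a Lagrangian subspace of $H_1(\partial X_w;\mathbb{Q})$. This subspace injects into $H_1(X_w;\mathbb{Q})$, because the white side of $M$ is a rational homology ball. The class $[\partial f]-m[\partial B_1]$ pairs trivially with these meridians and vanishes in $X_w$, so it is zero. As $\partial f$ is a simple closed curve, $m=1$.

Thus all short faces are bigons, and $s'$ is the number of unexposed top edges. If a Scharlemann cycle had no exposed edge, the edges of depth $\frac32$ in its stacks would form a great $\frac32$-cycle, contrary to Theorem~\ref{thm:web}. Hence $s'\le T-s$. So equality holds in \eqref{eq:short}, which proves both statements.
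\end{proof}

\begin{lemma}\label{lem:ray}
Let $\frac32\le\theta\le\frac{p-3}2$ and $c=\theta+\hf$. Suppose that $(u,\theta)$ is an end of an edge of $\Lambda$ whose other label $y$ has $|y|\le\theta$. Then $(u,\theta+1)$ is not a ghost, and the other label $y'$ of its edge satisfies $-\theta-1\le y'\le\theta$. If $y'=-\theta-1$, then $y=-\theta$, and the face between the two edges has one corner $c$ and all its other corners $-c$. The same holds with the signs of all labels reversed.
\end{lemma}

\begin{proof}
The side from $\theta$ to $y$ covers every label of depth greater than $\theta$. By Lemma~\ref{lem:faces}, its face is interior, so $(u,\theta+1)$ is not a ghost. The preceding side of this face covers $y'+1,\dots,\theta$. It cannot cover $-\theta-1$, which gives the bounds on $y'$.

If $y'=-\theta-1$, the preceding side covers $-\theta$. So the first side does not, and $y=-\theta$. Any further side leaving a corner $-c$ must also avoid covering $-\theta$. Hence it covers nothing, and leads to another corner $-c$.
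\end{proof}

\subsection{A large family of parallel edges}

We now fix a Scharlemann cycle $\sigma$ in $\Lambda$. If the ghost labelled $\frac32$ lies at a vertex of a Scharlemann cycle, we choose that cycle. We use the notation of Lemma~\ref{lem:height}, numbered so that $e_0$ is exposed.

The stacks of $e_1,\dots,e_{l-1}$ all reach depth $\frac32$. Induction with Lemma~\ref{lem:ray} gives the following for $1\le i\le l-1$ and $\theta\ge\frac32$.
\begin{itemize}
\item[$(\ast)$] The ends $(ik,\theta)$ and $(ik-d,-\theta)$ belong to edges of $\Lambda$ whose other labels have depth at most $\theta$. If both edges are horizontal, then the stack of $e_i$ reaches depth $\theta$.
\end{itemize}
For the second assertion, note that both edges are then horizontal at all smaller depths too. Each face in between has exactly one corner $c$, exactly one corner $-c$, and no others.

\begin{proposition}\label{prop:empty}
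The regions $\beta_2,\dots,\beta_{l-3}$, and at least one of $\beta_1$ and $\beta_{l-2}$, have weight zero.
\end{proposition}

\begin{proof}
For $1\le j\le l-2$, Lemmas~\ref{lem:regions} and~\ref{lem:annulus} give a disk $\beta_j'$ at depth $\frac32$ with $|\beta_j'|=|\beta_j|$, whose closure is disjoint from that of $\beta_j$. So the vertices $\pm\frac32$ lie in $\beta_0$ or $\beta_{l-1}$, and so do all of the pairwise disjoint disks $\beta_j'$. Therefore
\[
|\beta_1|+\dots+|\beta_{l-2}|\le (p-4)/2 .
\]
Suppose that $1\le i<i'\le l-1$ and that the stacks of $e_i$ and $e_{i'}$ both reach depth $\theta$. By the inequality above, we may apply Lemma~\ref{lem:annulus} repeatedly. It shows that one of the two disks they bound at depth $\theta$ has weight
\begin{equation}\label{eq:weight}
|\beta_i|+\dots+|\beta_{i'-1}|\le(p-4)/2.
\end{equation}

Now suppose that $|\beta_j|>0$, where $1\le j\le l-2$. Let $\theta$ be the least depth of a label in $\beta_j$. At such a label, each of the $l-1$ edges in $(\ast)$ is horizontal or ends at $\pm\hf$. By \eqref{eq:spacing}, at most one ends at $\pm\hf$. Hence both $\theta$ and $-\theta$ lie in $\beta_j$, and at least $l-3$ of the stacks reach depth $\theta$.

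In fact at most one stack fails to reach depth $\theta$. Otherwise there are $i\ne i'$ such that the edges at $(ik,\theta)$ and $(i'k-d,-\theta)$ both end at $\pm\hf$. Compare their heights with that of an edge of depth $\theta$ in a surviving stack. They exceed it by $ak$ or $ak-1$, and by $a'k$ or $a'k-1$, for distinct $a,a'\in\{1,\dots,l-1\}$. So the two heights differ by an integer between $k-1$ and $(l-2)k+1=\Delta-(2k-2)$. This is impossible, since both lie in $\{1,\dots,k-1\}$.

Suppose that the stacks of $e_i$ and $e_{i'}$ reach depth $\theta$, with $i\le j<i'$. Their edges of depth $\theta$ lie in $\beta_j$. So one of the two disks they bound has weight at most $|\beta_j|-2$, and the other has weight at least $p-|\beta_j|>p/2$. This contradicts \eqref{eq:weight}.

Thus either $j=1$ and the stack of $e_1$ is strictly shorter than all the others, or $j=l-2$ and the stack of $e_{l-1}$ is strictly shorter than all the others. These cannot both happen.
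\end{proof}

Choose $l-3$ consecutive regions of weight zero among $\beta_1,\dots,\beta_{l-2}$. Together with their boundaries, they contain
\[
N=(l-3)k+1
\]
parallel top edges. These join $(u,\hf)$ to $(u-d,-\hf)$, where $u$ ranges over an interval $I\subset[k,(l-1)k]$. We call their stacks, and all edges in these stacks, \emph{special}.

\begin{lemma}\label{lem:special}
Every special stack has length at least two. At each depth, the special edges are consecutive and parallel in $\Gamma$, with no vertices between them.
\end{lemma}

\begin{proof}
We induct on the depth. Suppose that the stacks at $u_1<u_2$ in $I$ reach depth $\theta+1$. By Lemma~\ref{lem:annulus}, the disk between their edges of depth $\theta+1$ has weight zero.

Let $u_1<u<u_2$. We claim that $(u,\theta+1)$ is not a ghost. For $\theta\ge\frac32$ this follows from Lemma~\ref{lem:ray}. For $\theta=\hf$, a ghost at $(u,\frac32)$ would make the top edge at $(u,\hf)$ exposed. By Lemma~\ref{lem:faces}, this edge would lie in a Scharlemann cycle, which is $\sigma$ by our choice. But the only exposed edge of $\sigma$ is $e_0$.

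These edges of $\Lambda$ must therefore cross the disk in order, joining $(u,\theta+1)$ to $(u-d,-\theta-1)$. Each bounds a face together with the corresponding edge of depth $\theta$. This face has no ghost, so it is an interior bigon. Finally, the two extreme special top edges are unexposed edges of $\sigma$, so all special stacks reach depth $\frac32$.
\end{proof}

\subsection{Folding and the proof of Theorem \ref{thm:main}}

Let $B$ be a longest special stack, with length $t$ and bigons $B_1,\dots,B_{t-1}$. By Lemma~\ref{lem:special} and Proposition~\ref{prop:R}, $2\le t<p/2$. Call a label \emph{deep} if its depth exceeds $t$. There are $p-2t\ge2$ deep labels. We will build an abstract surface by gluing the faces of $\Lambda$ along their corners on $H_c$ and $H_{-c}$, for $c\leq t$.

\medskip\noindent\emph{Circuits.}
Delete $e_0$ from $\Lambda$, so that there are exactly $\Delta$ edge ends with each label. For each $i$, pair $(u,i-\hf)$ with $(u,i+\hf)$ whenever both are present. At most one end with each of these two labels is left over, and we pair these with each other. We regard every pair as a corner labelled $i$.

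The edges and the even corners form a union of cycles, the black \emph{circuits}. The edges and the odd corners form the white circuits. A circuit is \emph{genuine} if it is the boundary of an interior face not adjacent to $e_0$. Since $\Lambda$ has $\Delta p/2+1$ edges, it has $\Delta(p-2)/2+1$ interior faces. So at least $\Delta(p-2)/2-1$ circuits are genuine.

\medskip\noindent\emph{Links and paths.}
Join $(u,\hf)$ to $(u-d,-\hf)$ by an abstract arc, called a \emph{link}, for each $u\ne0$. Inductively, for $1\le c\le t-1$, whenever two ends with labels $\pm(c-\hf)$ are linked, link the other ends of the corners $\pm c$ which contain them. Every end whose label is not deep now lies on exactly one link. The two ends of a special edge are linked to each other.

The edges and links form \emph{paths}. Some are closed. The other $\Delta(p-2t)/2$ join two deep labels, and we call them \emph{long}. Links at depth $\hf$ respect the regions of $\sigma$ by Lemma~\ref{lem:height}. Those at greater depth do so because their two labels are joined by an edge of $B$. Thus a path containing an edge inside some region has all its edges inside that region.

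\medskip\noindent\emph{The surface.}
Span each circuit by a disk, and remove a smaller open disk from it if the circuit is not genuine. For each link attach two bands, one joining the black disks at its two ends and one joining the white disks. One side of each band continues the edges, and the other continues the corners. Besides the punctures, the boundary now consists of:
\begin{enumerate}[(i)]
\item $(t-1)\Delta$ squares, each made of two links and two corners $\pm c$ with $1\le c\le t-1$;
\item $k$ cycles of links and corners labelled $0$, one for each residue class of vertices modulo $k$;
\item two copies of each closed path;
\item \emph{long circuits}, in which long paths alternate with \emph{deep corners}.
\end{enumerate}
Here a deep corner is either a corner between two deep labels or a \emph{folded corner}, made of a corner $t$, a link, and a corner $-t$.

Cap off the squares. Cap off the $k-1$ cycles in (ii) belonging to nonzero residue classes. Cap off both copies of each closed path formed by a special edge and its link. Each bigon of a special stack now lies in a sphere. Discard these spheres, and call what remains $\Sigma$. A stack has one more edge than it has bigons, so the last two steps add $2N$ to the Euler characteristic. Hence
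\begin{equation}\label{eq:chi}
\chi(\Sigma)\ \ge\ \tfrac{1}{2}\Delta(p-2)-1-2t\Delta+(t-1)\Delta+(k-1)+2N .
\end{equation}

\begin{lemma}\label{lem:disk}
Some component $\Sigma_0$ of $\Sigma$ is a disk made from genuine circuits with no corner labelled $0$. Its boundary is either a closed path, or a long circuit whose deep corners all lie between the same two labels.
\end{lemma}

\begin{proof}
Order the deep labels cyclically, with the folded corners between $-t-\hf$ and $t+\hf$. A long path has an odd number of edges and links in total, so its end labels differ by an odd integer. Long circuits can therefore be oriented as faces were, and they have winding numbers with respect to the deep labels.

Fix a deep label. It is an end of $\Delta$ long paths, and each other long path covers it on exactly one side. So the winding numbers of the long circuits add up to $w=\frac12\Delta(p-2t)-\Delta$. By \eqref{eq:chi},
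\begin{equation}\label{eq:count}
\chi(\Sigma)-w\ \ge\ 2N+k-2-\Delta\ =\ (l-5)k+1\ >\ 0 .
\end{equation}
Let $\Sigma_0$ be a component whose Euler characteristic exceeds the sum of the winding numbers of its long circuits.

We claim that $\partial\Sigma_0$ contains a path. If not, all edges in the circuits of $\Sigma_0$ are special. Such a circuit with a corner other than $0$ is a bigon of a special stack, and these were discarded. A circuit with only corners $0$ and only special edges would run through all the top edges of a residue class modulo $k$, apart from $e_0$. But $I$ misses every $u$ with $0<u<k$, and also misses one of $k$ and $(l-1)k$. This proves the claim.

It follows that $\Sigma_0$ is a disk, bounded by a closed path or by a long circuit of winding number zero. In particular it contains no puncture, and does not contain the uncapped cycle of type (ii). In a long circuit of winding number zero, all paths join the same two labels. So in either case the edges in $\partial\Sigma_0$ meet at most one region of $\sigma$.

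Suppose that $\Sigma_0$ contained the capped cycle for a residue $u$ with $0<u<k$. Then $\partial\Sigma_0$ would contain the edges at $(u,\hf)$ and $(u-k,\hf)$, which are not special. These lie in $\beta_0$ and $\beta_{l-1}$, a contradiction.
\end{proof}

It remains to turn this abstract disk into an embedded one.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cF$ be the set of faces of $\Lambda$ used in $\Sigma_0$. They all lie in one side $Y$ of $\Ph$.

A special edge in a face of $\cF$ is the last edge of its stack, of some depth $c-\hf$ with $2\le c\le t$. The face has corners $\pm c$ at the ends of this edge, and we call these corners \emph{inert}. That side of the edge covers the label $(p-1)/2$, so by Lemma~\ref{lem:faces} a face has at most one pair of inert corners. A face with inert corners is not a bigon, since stacks are maximal.

Call all other corners $\pm c$ with $1\le c\le t$ \emph{active}. The links pair each active corner $c$ with an active corner $-c$. Each such pair contributes $-1$ to $\chi(\Sigma_0)$, while each inert pair contributes $0$. Hence $\cF$ has exactly $|\cF|-1$ active pairs.

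For each $c$ with $1\le c\le t$ and $H_c\subset Y$, let $N_c\subset\Ph$ be a neighborhood of the union of the vertices $\pm(c-\hf)$, the special edges joining them, and the bigons of $\Gamma$ between these edges. By Lemma~\ref{lem:special}, $N_c$ is a disk of weight two. Put $J_c=\partial N_c$. The boundaries of the faces in $\cF$ cross $J_c$ once for each active corner $\pm c$. They cross outward for $c$ and inward for $-c$.

For $c<t$, let $\cH_c$ be the tube around $B_c$, with $N_c$ as one of its feet. The faces in $\cF$ are disjoint from $B_c$. A curve disjoint from $B_c$ runs over $\cH_c$ according to its intersections with $J_c$, and it can be pushed off $\cH_c$ if it misses $J_c$.

Suppose that a face in $\cF$ has only one corner which is not inert. It is then a triangle with inert corners $\pm c$. By Lemma~\ref{lem:ray}, its third corner $j$ satisfies $|j|\le c$, and $j\ne0$. If $c<t$, this face runs once over $\cH_{|j|}$ and can be pushed off all other handles, contrary to Lemma~\ref{lem:handle}. We conclude:
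\begin{itemize}
\item[$(\ast\ast)$] Every face in $\cF$ has a corner which is not inert. If it has only one, then it has inert corners $\pm t$.
\end{itemize}

On each $J_c$ there are equally many inward and outward crossings. Pair them by nested or disjoint subarcs of $J_c$, each joining crossings of opposite sign. Band the faces together along these arcs, innermost first. This gives an oriented surface embedded in $Y\cap X$ and disjoint from every $J_c$ and $B_c$. We have used $|\cF|-1$ bands, so its Euler characteristic is one, and some component $E$ is a disk. The faces and bands making up $E$ form a tree. We push $\partial E$ off the tubes $\cH_c$. There are two cases.

\medskip\noindent\emph{Case 1: $\partial\Sigma_0$ has no folded corner.}
Then no face in $\cF$ has a corner $\pm t$. By $(\ast\ast)$, every face has at least two corners which are active or deep. A tree has fewer edges than vertices, so the faces of $E$ have $m\ge2$ deep corners in total. By Lemma~\ref{lem:disk}, these lie on a single handle $H_i$ with $i\ne0$, whose two ends are joined by a long path. So $\partial E$ runs $m$ times in one direction over $\cH=H_i$, and the sphere of Lemma~\ref{lem:handle} has weight $p-2$.

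\medskip\noindent\emph{Case 2: $\partial\Sigma_0$ has folded corners.}
Then all its deep corners are folded, so every corner in $\cF$ is active or inert. By $(\ast\ast)$, each face has an active corner. Thus the tree has at least two leaves, and each leaf has inert corners $\pm t$. Since $\partial E$ misses $J_t$, it runs $m\ge2$ times, always in the same direction, along $H_t$, across $N_t$, and back along $H_{-t}$.

Let $\cH$ be the union of $H_t$, $H_{-t}$ and a collar of $N_t$. After $\Ph$ is pushed slightly off $N_t$, away from $Y$, this is a $1$-handle. Its ends are the vertices $\pm(t+\hf)$, which are joined by a long path. Its lateral boundary has weight two, so the sphere of Lemma~\ref{lem:handle} has weight $p$.

\medskip
In both cases, Lemma~\ref{lem:handle} says that $Y$ is black and that the core of $\cH$ is nonzero in $H_1(Y,\Ph)$. But this core lies in the ball of Lemma~\ref{lem:regions}. Its two ends lie in the same region of $\sigma$, because a path joins them. So it is zero in $H_1(Y,\Ph)$.

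This contradiction shows that $l\le4$ whenever $p\geq 4$. Up to homeomorphism, the lens spaces of order $2$, $3$ and $4$ are $\mathbb{R}P^3$, $L(3,1)$ and $L(4,1)$.
\end{proof}

\section{Knots with two reducible surgeries}\label{sec:two}

We use the integers $V_s=V_s(K)$, $s\in\Z$, from knot Floer homology. Put $\delta_s=V_s-V_{s+1}$. Then $\delta_s\in\{0,1\}$ \cite{Rasmussen}, and the relation $V_{-s}=V_s+s$ (see \cite{HLZ}) gives
\begin{equation}\label{eq:sym}
\delta_{-s-1}=1-\delta_s .
\end{equation}
For $n>0$ and $|s|\le n/2$, the formula of Ni and Wu \cite[Proposition 1.6]{NiWu} reads
\begin{equation}\label{eq:d}
d(S^3_n(K),[s])=\frac{s^2}{n}-s+\frac{n-1}{4}-2V_s .
\end{equation}
The next lemma is a variant of a relation found by Bodish and DeYeso \cite{BD}.

\begin{lemma}\label{lem:eps}
Suppose that $n=lr>0$ and $S^3_n(K)=Y_1\#Y_2$, where $|H_1(Y_1)|=l$ and $|H_1(Y_2)|=r$. Put $\epsilon_s=\delta_s-\delta_{s+r}$ for $-n/2\le s\le n/2-r-1$. Then any $l$ consecutive $\epsilon_s$ have sum $1$. In particular, $\epsilon_s$ depends only on $s$ modulo $l$.
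\end{lemma}

\begin{proof}
Write $d(s)=d(S^3_n(K),[s])$. By additivity under connected sum \cite{OS}, $d(s)$ is the sum of a function of period $l$ and a function of period $r$. Hence $d(s+l+r)-d(s+l)-d(s+r)+d(s)=0$. By \eqref{eq:d}, this says that $(V_s-V_{s+l})-(V_{s+r}-V_{s+r+l})=1$ whenever $-n/2\le s$ and $s+l+r\le n/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
A cable has only one reducing slope \cite{Moser, Scharlemann}, so $K$ is not a cable. The two slopes are consecutive, and after mirroring they are positive. By Theorem~\ref{thm:main}, the odd one is $n=3r$ and has a lens space summand of order $3$, where $r$ is coprime to $6$. The even one is $n'=n\pm1=l'r'$ and has a lens space summand of order $l'\in\{2,4\}$, where $r'$ is odd. If $r=1$ we obtain the conclusion of the theorem, so suppose $r\ge5$.

Apply Lemma~\ref{lem:eps} to $n'$. Some residue class modulo $l'$ has $\epsilon_s=1$, and hence $\delta_{s+r'}=0$. Thus
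\begin{equation}\label{eq:even}
\delta_s=0\ \text{ for all $s\in[\,r'-n'/2,\ n'/2-1\,]$ in some residue class modulo $l'$.}
\end{equation}

Now apply the lemma to $n$, so that $\epsilon_s$ is defined for $-(3r-1)/2\le s\le (r-3)/2$. By \eqref{eq:sym}, $\epsilon_{-s-r-1}=\epsilon_s$. This symmetry fixes the class of $r+1$ modulo $3$, and exchanges the classes of $1$ and $1-r$. Since the three values sum to $1$, the common value on the last two classes is $0$ or $1$. It is not $1$, because $\epsilon_1=1$ forces $\delta_1=1$, while $\epsilon_{1-r}=1$ forces $\delta_1=0$. Hence $\epsilon_s=1$ for $s\equiv r+1$, and $\epsilon_{-2}=0$. Using \eqref{eq:sym} again, we obtain
\begin{equation}\label{eq:odd}
\delta_s=1\ \text{ for } s\equiv r+1\ (\mathrm{mod}\ 3) \text{ with } -\tfrac{3r-1}2\le s\le\tfrac{r-3}2,
\qquad\text{and}\qquad \delta_1+\delta_{r-2}=1 .
\end{equation}

If $l'=2$, the interval in \eqref{eq:even} is $[0,r'-1]$, which contains $[0,r]$. By \eqref{eq:odd}, $\delta_s=1$ for one of the odd numbers $1$ and $r-2$. Also $\delta_0=1$ if $r\equiv2\pmod3$, and $\delta_2=1$ if $r\equiv1\pmod 3$. This contradicts \eqref{eq:even}.

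If $l'=4$, the interval is $[-r',2r'-1]$, and $r\ne5$ because $r'$ is odd. For $r\ge11$, the subinterval $[-r',(r-3)/2]$ contains at least twelve integers. So \eqref{eq:odd} gives $\delta_s=1$ somewhere in every class modulo $4$. For $r=7$ we have $r'=5$, and \eqref{eq:odd} gives $\delta_{-4}=\delta_{-1}=\delta_2=1$ and $\delta_1+\delta_5=1$. In either case \eqref{eq:even} fails.
\end{proof}

\end{document}
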